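\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Blow up for the Zakharov system]{Finite time blow up for the energy critical\\ Zakharov system: the full range of exponents}
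\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\nu>\frac12$ the 4D Zakharov system has smooth radial solutions of finite mass which blow up by concentrating the ground state at the rate $\lambda(t)=t^{-\frac12-\nu}$, and that no solution does so for $\nu\le\frac12$. For $\nu>1$ our solutions have finite energy and the blow up is of type II. Krieger and Schmid obtained such solutions for large irrational $\nu$, subject to numerical non-degeneracy assumptions. We need no such assumptions. The main new ingredient is a monotone quadratic functional for the linearized system.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the Zakharov system
\begin{equation}\label{Z}
\begin{cases}
\; i\partial_t\psi+\Delta\psi=-n\psi &\text{in }(0,t_0]\times\R^4,\\
\; \Box n=\Delta(|\psi|^2) &\text{in }(0,t_0]\times\R^4,
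\end{cases}
\end{equation}
where $\Box=-\partial_t^2+\Delta$. It was proposed in \cite{Z} as a model for Langmuir waves, with $\psi$ the complex envelope of the electric field and $n$ the real ion density. The mass $\|\psi\|_{L^2}^2$ and the energy
\[
E=\int_{\R^4}|\nabla\psi|^2-n|\psi|^2+\tfrac12n^2+\tfrac12\big||\nabla|^{-1}\partial_tn\big|^2\,dx
\]
are formally conserved. In four dimensions the system is energy critical and has the static solutions $(W_\lambda,W_\lambda^2)$, where
\[
W(x)=\Big(1+\frac{|x|^2}{8}\Big)^{-1},\qquad W_\lambda(x)=\lambda W(\lambda x).
\]

We refer to \cite{CHN} for the local theory and to \cite{GN,CN} for the dynamics below the ground state. Blow up solutions were constructed in dimension two in \cite{GM}, with stability proved in \cite{GLM}, and in dimension three in \cite{Yin}. In these two dimensions, radial solutions of negative energy blow up in finite time \cite{Liu}. In dimension four, the only construction that we know of is that of Krieger and Schmid \cite{KS1,KS2}. They obtain type II solutions which concentrate $W$ at the rate $t^{-\frac12-\nu}$ for sufficiently large irrational $\nu$. Their theorem depends on a list of numerical non-degeneracy assumptions, whose verification is deferred to a separate paper.

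We remove these assumptions and determine all exponents which occur.

\begin{thm}\label{thm:main}
Let $\nu>\frac12$, $\alpha_0\in\R$ and $\lambda(t)=t^{-\frac12-\nu}$. There are $t_0>0$ and a radial solution $(\psi,n)\in C^\infty((0,t_0]\times\R^4)$ of \eqref{Z} of the form
\[
\psi=t^{i\alpha_0}W_{\lambda(t)}+\tilde\psi,\qquad n=W_{\lambda(t)}^2+\tilde n,
\]
with the following properties.
\begin{enumerate}
\item[(i)] For each $t$ we have $\psi(t)\in L^\infty\cap H^s$ for $0\le s<2\nu-1$, $n(t)\in H^s$ for all $s$, and $\partial_tn(t)\in\dot H^{-1}$.
\item[(ii)] As $t\to0$,
\[
\lambda^{-1}\|\tilde\psi\|_{L^\infty}+\lambda^{-2}\|\tilde n\|_{L^\infty}+\|\nabla\tilde\psi\|_{L^2(|x|\le t)}\to0,
\]
and the limits $\psi_0=\lim\psi(t)$, $n_0=\lim\tilde n(t)$ exist in $L^2$.
\item[(iii)] If $\nu>1$, then $(\psi,n,\partial_tn)$ is bounded in $H^1\times L^2\times\dot H^{-1}$, and $\tilde\psi(t)\to\psi_0$ in $\dot H^1$. In particular
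\[
\|\tilde\psi(t)\|_{H^1(|x|\le t^{1/2})}+\|\tilde n(t)\|_{L^2(|x|\le t^{1/2})}\to0.
\]
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:opt}
Let $\nu>-\frac12$ and $\lambda(t)=t^{-\frac12-\nu}$. Suppose that a distributional solution of \eqref{Z}, not necessarily radial, satisfies
\[
\lim_{t\to0}\Big(\big\||\psi|^2-W_\lambda^2\big\|_{L^2(|x|\le A/\lambda)}+\|n-W_\lambda^2\|_{L^2(|x|\le A/\lambda)}\Big)=0
\]
for every $A>0$. Then $\nu>\frac12$.
\end{thm}

\begin{rem}
With $\alpha_0=0$, Theorem~\ref{thm:main} gives all conclusions of \cite[Theorem 1.1]{KS2}, unconditionally and for every $\nu>1$. The solutions are moreover smooth, also across the cone $|x|=t$. We use no result from \cite{KS1,KS2}.
\end{rem}

\begin{rem}
For $\frac12<\nu\le1$ we obtain finite mass, but not finite energy. Proposition~\ref{prop:energy} shows that the threshold $\nu=1$ in (iii) is sharp for solutions whose remainder in the light cone is smaller than $|(\lambda^{-1})'|$ by a power of $t$, as ours is. We leave open whether finite energy solutions with a larger remainder can have these slower rates.
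\end{rem}

\section{Outline of the strategy and the main difficulties}

We first construct an approximate solution whose errors vanish to infinite order at $t=0$. The method of prescribed rates is due to Krieger, Schlag and Tataru \cite{KST}, and its Schr\"odinger version to Perelman \cite{P}. The four spatial scales that we use, $\lambda^{-1}\ll t\ll t^{1/2}\ll1$, are those of \cite{KS1}. We organize the iteration by polyhomogeneous expansions, as Kadar \cite{K} does for wave equations. Logarithms are allowed throughout, so no arithmetic condition on $\nu$ arises. At the scale $t$ we select the solution which is smooth across the cone.

The main difficulty is the linearized system. In \cite{KS2} the density is eliminated, and the numerical assumptions serve to invert the resulting non-local operator. We keep the density as an unknown and work with the linearized energy. Put $\delta=(t\lambda)^{-1}$, which tends to zero exactly when $\nu>\frac12$. The energy fails to be coercive in three ways.
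\begin{itemize}
\item It degenerates along the resonance $\kappa W_\lambda$, $\kappa\in\mathbb C$. However, the first correction of the approximate solution contributes a term $c_1\delta^2|\kappa|^2$. The constant $c_1$ is an explicit positive multiple of $\nu^2-\frac14$.
\item It degenerates along the scaling mode. We control this mode, again with weight $\delta$, through the $\dot H^{-1}$ norm of the density perturbation $m$.
\item It contains the indefinite term $-2\mu\Re\kappa$, where $\mu=\int mW_\lambda^2$. The wave equation shows that this term has a good sign on time average, up to errors involving $\mu$. The Schr\"odinger equation shows that $\mu$ is small on time average.
\end{itemize}
Since $\kappa$ and the scaling mode are controlled only with the weight $\delta$, the time derivative of the energy contains large terms. We cancel them by a virial correction, in the spirit of Rapha\"el--Szeftel \cite{RS} and Jendrej \cite{J}; see also \cite{Li}. The result is a monotone quadratic form which is positive on the hyperplane $\mu=0$. Exact solutions are then obtained by compactness as in \cite{M}, with a one dimensional shooting argument as in \cite{CMM}.

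\section{Organization of the paper}

Section~\ref{sec:approx} describes the approximate solution and the equations for the corrections. The linear estimate is proved in Section~\ref{sec:lin}, Theorem~\ref{thm:main} in Section~\ref{sec:constr}, and the optimality statements in Section~\ref{sec:opt}. Section~\ref{sec:tech} contains the construction of the approximate solution and the higher order energy estimates.

\section{Remarks on notation}

Except in Theorem~\ref{thm:opt}, all functions and vector fields are radial. We write $r=|x|$, $\|\cdot\|=\|\cdot\|_{L^2(\R^4)}$, $\la f,g\ra=\Re\int\bar fg$ and $\la r\ra=(1+r^2)^{1/2}$. Until Section~\ref{sec:tech}, $z_1,z_2$ denote the real and imaginary parts of $z$. We fix a smooth cutoff $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and set
\begin{gather*}
\beta=\nu+\tfrac12,\quad \ell=t^\beta=\lambda^{-1},\quad\delta=\ell/t,\quad\sigma=2\beta-2,\quad\eta=\min(1,\sigma),\quad\epsilon_0=\eta/4,\\
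R=r/\ell,\qquad a=r/t,\qquad y=r/\sqrt t,\qquad\omega=y\la y\ra^{-\epsilon_0}.
\end{gather*}
Let $Y=W+x\cdot\nabla W$ and $G=2WY=(2+x\cdot\nabla)W^2$. Then $(\Delta+3W^2)Y=0$ and $\int W^3Y=0$. The rescaled profiles
\[
\W=\ell^{-1}W(R),\qquad\Y=\ell^{-1}Y(R),\qquad\G=\ell^{-2}G(R)
\]
satisfy $t\partial_t\W=-\beta\Y$ and $t\partial_t\W^2=-\beta\G$.

We put $\|f\|_k=\sum_{|\alpha|+|\alpha'|\le k}\|x^\alpha\partial^{\alpha'}f\|$. A function is \emph{negligible} if all these norms, for it and its time derivatives, are $O(t^N)$ for every $N$. The symbol $o(\cdot)$ refers to $t\to0$. Constants may depend on $\nu$ and $\alpha_0$.

\section{The approximate solution and the equations for the corrections}\label{sec:approx}

\subsection{The first corrections}
Let $\Gamma=\Delta^{-1}G=O(R^{-2}\log R)$ and $Q=\beta\Gamma+\beta^2R\Gamma'$. Since $\int(x\cdot\nabla\Gamma)\Delta\Gamma=\|\nabla\Gamma\|^2$ in four dimensions,
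\begin{equation}\label{Q}
\partial_t^2\W^2=\Delta\big(t^{-2}Q(R)\big),\qquad\int QG=\beta(\beta-1)\|\nabla\Gamma\|^2=:2c_1.
\end{equation}
Thus $c_1>0$ for $\nu>\frac12$. Let $U$ solve $(\Delta+3W^2)U=-QW$ with $U(0)=0$. Variation of constants gives $U=c_0+O(R^{-2}\log^2R)$ for a constant $c_0$, with corresponding bounds for the derivatives. Put $V_0=Q+2WU$, so that $(\Delta+W^2)U=-V_0W$. We pair the first equation for $U$ with $Y\sim-8R^{-2}$ and the second with $W\sim8R^{-2}$. Green's formula gives $32\pi^2c_0=c_1$ and
\begin{equation}\label{sign}
\int V_0W^2=-c_1<0.
\end{equation}

\subsection{Basic facts on the approximate solution}
\begin{defn}
Let $\phi$ be complex and $V$ real valued, and put $\tilde\phi=\phi-\W$, $\tilde V=V-\W^2$. The pair $(\phi,V)$ is \emph{admissible} with constant $A$ if for $r\le2t$
\begin{equation}\label{A1}
\sum_{j,k\le1}|(t\partial_t)^j(r\partial_r)^k\tilde\phi|\le A\frac\delta t,\qquad
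\sum_{j+k\le1}\big|(t\partial_t)^j(r\partial_r)^k\big(\tilde V-t^{-2}V_0(R)\big)\big|\le At^{\epsilon_0-2},
\end{equation}
and for $r\ge t$
\begin{equation}\label{A2}
\begin{gathered}
(1+\omega^2)|\phi|+t|\phi_t|\le\frac At,\qquad(1+\omega^2)|\phi_r|+t|\phi_{rt}|\le\frac At\Big(\frac1r+\frac\omega{\sqrt t}\Big),\\
|\tilde V|+t|\tilde V_t|\le A\big(t^{\epsilon_0}r^{-2}+t^{-1}\big).
\end{gathered}
\end{equation}
\end{defn}

Let $B=t^{i\alpha_0}\chi(y)\W$. The following is proved in Section~\ref{sec:tech}.

\begin{prop}\label{prop:app}
Let $\nu>\frac12$. There are smooth functions $\psi_*,n_*$ on $(0,\frac14]\times\R^4$, with $n_*$ real, such that the following holds for all $\epsilon>0$.
\begin{enumerate}
\item[(a)] The errors $e_1=(i\partial_t+\Delta+n_*)\psi_*$ and $e_2=\Delta|\psi_*|^2-\Box n_*$ are negligible, and $\int e_2\,dx=0$.
\item[(b)] The pair $(\phi_*,V_*)=(t^{-i\alpha_0}\psi_*,\,n_*-\alpha_0/t)$ is admissible. For $h\in\{\psi_*,n_*\}$ and $j\le1$ we have $|\partial_t^j\partial_x^\alpha h|\lesssim_\alpha t^{-C_\alpha}\la r\ra^{2j+|\alpha|-2}$.
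\item[(c)] For $0\le s<\min(\sigma,2)$ and some $s'>0$,
\[
\|\psi_*-B\|_{H^s}+\|n_*-\W^2\|_{H^{s'}}\lesssim t^{-\epsilon},\qquad\ell\|\psi_*-B\|_{L^\infty}+\ell^2\|n_*-\W^2\|_{L^\infty}=o(1).
\]
\item[(d)] As $r\to\infty$, locally uniformly in $t>0$, we have $\partial_t^j\partial_x^\alpha\psi_*=O(r^{2j+|\alpha|-2\beta+\epsilon})$ and $\partial_t^j\partial_x^\alpha n_*=O(r^{-4+\epsilon})$.
\end{enumerate}
\end{prop}

\subsection{The equations for the corrections}
We look for a solution
\[
\psi=\psi_*+t^{i\alpha_0}z,\qquad n=n_*+m,\qquad m=\nabla\cdot u.
\]
Put $f=-t^{-i\alpha_0}e_1$ and $g=-\nabla\Delta^{-1}e_2$. Both are negligible, the second because $e_2$ is radial with mean zero. Then \eqref{Z} holds if $w=(z,u,v)$ solves
\begin{equation}\label{lin}
iz_t+\Delta z+Vz+m\phi=f,\qquad u_t=v,\qquad v_t=\nabla\big(m-2\Re(\bar\phi z)\big)+g
\end{equation}
with the coefficients
\begin{equation}\label{mid}
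\phi=\phi_*+\tfrac12z,\qquad V=V_*+\tfrac12m.
\end{equation}
It therefore suffices to estimate the linear system \eqref{lin} for arbitrary admissible pairs.

\section{The linear estimate}\label{sec:lin}

In this section $(\phi,V)$ is admissible with a fixed constant, $f$ and $g$ are fixed negligible functions, and $w$ is a Schwartz solution of \eqref{lin}.

\subsection{Norms and main statement}
We decompose
\[
m=b\G+m^\perp,\qquad z=\kappa\W+b\Y+z^\perp,\qquad\la m^\perp,\G\ra=0,\qquad\int z^\perp\W^3=0,
\]
with $b\in\R$ and $\kappa=\kappa_1+i\kappa_2$. We set $\mu=\la m,\W^2\ra=\la m^\perp,\W^2\ra$ and
\[
\cL^2=t^{-2}\|u\|^2+t^{-1}\|\omega z\|^2,\qquad\cN^2=\|\nabla z^\perp\|^2+\delta^2|\kappa|^2+\|m^\perp\|^2+\|v\|^2+\cL^2.
\]
Then $|\mu|\lesssim\cN$, and $\delta|b|\lesssim\cL$ because $\|\nabla\G\|\sim\ell^{-1}$. Write $[z]=|\nabla z|+|z|/r$. Hardy's inequality and the decay of $W,Y,G$ give
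\begin{equation}\label{basic}
\begin{gathered}
\delta\|[z]\|+\delta\|m\|+\|[z]\|_{L^2(r\ge t)}+\|m\|_{L^2(r\ge t)}\lesssim\cN,\\
\|r[z]\|_{L^2(r\le2t)}\lesssim t|\log t|\cN,\qquad\|rm\|_{L^2(r\le2t)}\lesssim t\cN.
\end{gathered}
\end{equation}
We shall also use the pointwise inequality
\begin{equation}\label{pt}
t^{-1}\lesssim t^{-1/2}\omega/r+t^{-1}\omega^2,
\end{equation}
which shows in particular that $\|z\|\lesssim\delta^{-1}\cN$.

\begin{prop}\label{prop:lin}
There is $N_0$ such that for each $N\ge N_0$ there are $t_N>0$ and a quadratic form $\cF_N$ in $w$, depending continuously on $t,\phi(t),V(t)$, such that for $t\le t_N$
\begin{gather}
C^{-1}\cN^2\le\cF_N+2\kappa_1\mu\le C\cN^2,\label{F1}\\
\frac d{dt}\big(t^{-N}\cF_N\big)\le-t^{-N-1}\cN^2+\ell.\label{F2}
\end{gather}
The constant $C$ does not depend on $N$. Moreover $|\mu'|\lesssim\ell^{-1}\cN$.
\end{prop}

\subsection{The perturbative terms}
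\begin{lem}\label{lem:pert}
We have
\begin{gather}
t\|\nabla(\overline{\tilde\phi}\,z)\|+t^2\|\nabla(\overline{\tilde\phi_t}\,z)\|\lesssim\cN,\label{P1}\\
\int(|\tilde V|+t|\tilde V_t|)|z|^2+\int_{r\le2t}r|\tilde V_r||z|^2\lesssim\cN^2,\label{P2}\\
-\int\tilde V|z|^2=c_1\delta^2|\kappa|^2+O(\cL\cN)+o(\cN^2).\label{P3}
\end{gather}
If $f=0$, then also $|t(\cL^2)'|\lesssim\cN^2$.
\end{lem}

\begin{proof}
The first two bounds in \eqref{A2} hold for $\W$, hence for $\tilde\phi$. So \eqref{P1} follows from \eqref{A1}, \eqref{A2} and \eqref{basic}.

In \eqref{P2} and \eqref{P3}, the region $r\ge t$ contributes $o(\cN^2)+O(\cL\cN)$, by \eqref{A2} and \eqref{pt}. In $r\le2t$ the term $\tilde V-t^{-2}V_0(R)$ contributes $O(t^{\epsilon_0}\log^2t\,\cN^2)$. The functions $V_0$ and $RV_0'$ are $O(\la R\ra^{-3/2})$, and
\[
\int t^{-2}\la R\ra^{-3/2}(\W^2+\Y^2)\lesssim\delta^2,\qquad\int_{r\le2t}t^{-2}\la R\ra^{-3/2}|z^\perp|^2\lesssim\delta^{3/2}\cN^2.
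\]
This gives \eqref{P2}. With \eqref{sign}, $\delta|b|\lesssim\cL$ and Cauchy--Schwarz, it also gives \eqref{P3}.

For the last claim it suffices to bound
\[
\frac d{dt}\|\omega z\|^2=\int\partial_t(\omega^2)|z|^2+2\Im\int\bar z\,\nabla\omega^2\cdot\nabla z+2\Im\int u\cdot\nabla(\omega^2\phi\bar z)
\]
by $\cN^2$. The first term is $O(\cL^2)$. For the second, use \eqref{basic} with $|\nabla\omega^2|\lesssim r/t$ in $r\le t$ and $|\nabla\omega^2|\lesssim\omega/\sqrt t$ in $r\ge t$. In $r\le t$ we have $\omega^2(|\phi|+r|\phi_r|)\lesssim\delta$. Together with \eqref{A2} this gives $\|\nabla(\omega^2\phi\bar z)\|\lesssim\cN/t$, and $\|u\|\le t\cN$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}
Until the last step we assume $f=g=0$. Put $L=-\Delta-\W^2$ and $q=m-2\W z_1$. By \eqref{P1},
\begin{equation}\label{vt}
\|v_t-\nabla q\|\lesssim\cN/t.
\end{equation}

\medskip\noindent\textbf{Step 1}: \emph{the energy.} Let
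\[
H=\int|\nabla z|^2-V|z|^2-2m\Re(\bar\phi z)+\tfrac12m^2+\tfrac12|v|^2,
\]
and let $H_0$ be the same expression for $(\phi,V)=(\W,\W^2)$. Then
\[
H_0=\la(L-2\W^2)z_1,z_1\ra+\la Lz_2,z_2\ra+\tfrac12\|q\|^2+\tfrac12\|v\|^2,
\]
which does not depend on $b$. Since $L\W=0$, it follows that $H_0=H_0(z^\perp,m^\perp,v)-2\kappa_1\mu$.

On radial $\dot H^1$, the problem $-\Delta h=\Lambda W^2h$ has the simple eigenvalues $1,3,6,\dots$, and the first two eigenfunctions are $W$ and $Y$. This is seen by stereographic projection, see \cite{BE}. Write $z_1^\perp=b_1\Y+\zeta$, with $\zeta$ orthogonal to $\W$ and $\Y$ in $\dot H^1$. Then
\[
H_0(z^\perp,m^\perp,v)\ge\tfrac12\|\nabla\zeta\|^2+\tfrac23\|\nabla z_2^\perp\|^2+\tfrac12\|m^\perp-b_1\G-2\W\zeta\|^2+\tfrac12\|v\|^2.
\]
As $m^\perp$ is orthogonal to $\G$, the right side controls $\|\nabla z^\perp\|^2+\|m^\perp\|^2+\|v\|^2$. By \eqref{P1} and $m=\nabla\cdot u$ we have $\int m\overline{\tilde\phi}z=O(\cL\cN)$. With \eqref{P3} we conclude that for small $t$
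\begin{equation}\label{coerc}
2c\cN^2-C\cL^2\le H+2\kappa_1\mu\le C\cN^2,\qquad c>0.
\end{equation}
The system is Hamiltonian, so $H'=-\int V_t|z|^2-2\int m\Re(\bar\phi_tz)$. By \eqref{P1} and \eqref{P2},
\begin{equation}\label{Hdot}
\beta^{-1}tH'=\int\G|z|^2+2\la m,\Y z_1\ra+O(\cN^2).
\end{equation}

\medskip\noindent\textbf{Step 2}: \emph{the virial correction.} Let $\xi=\chi(a)x$ and $\mathcal V=\Im\int\bar z\,\xi\cdot\nabla z$. By \eqref{basic}, $\mathcal V=o(t\cN^2)$. We have
\begin{align*}
\mathcal V'={}&2\int\partial_r(r\chi(a))|z_r|^2-\tfrac12\int(\Delta\nabla\cdot\xi)|z|^2+\int(\xi\cdot\nabla V)|z|^2\\
&-2\Re\int m\bar\phi\big(\xi\cdot\nabla z+\tfrac12(\nabla\cdot\xi)z\big)+\Im\int\bar z\,\xi_t\cdot\nabla z.
\end{align*}
The contribution of $\tilde V$ is $O(\cN^2)$ by \eqref{P2}. That of $\tilde\phi$ is $\lesssim\frac\delta t\|rm\|_{L^2(r\le2t)}\|[z]\|\lesssim\cN^2$. Replacing $\xi$ by $x$ in the remaining terms costs at most $C\int_{r\ge t}[z]^2+|m|[z]\lesssim\cN^2$. Since $x\cdot\nabla\W^2=\G-2\W^2$,
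\[
\mathcal V'=2\la Lz,z\ra+\int\G|z|^2-2\la m,\W(2+x\cdot\nabla)z_1\ra+O(\cN^2).
\]
We subtract this from \eqref{Hdot}. With $\cA=3+x\cdot\nabla$, we get
\[
\beta^{-1}tH'-\mathcal V'=-2\la Lz,z\ra+\la m,\cA(2\W z_1)\ra+O(\cN^2).
\]
Write $2\W z_1=b\G+h$, where $h=2\kappa_1\W^2+2\W z_1^\perp$, so that $q=m^\perp-h$. From $L\Y=\W\G$, $\cA^*=2-\cA$ and $\cA\W^2=\W^2+\G$ we obtain
\begin{align*}
2\la Lz,z\ra&=b^2\|\G\|^2+2b\la\G,h\ra+O(\cN^2),\\
\la m,\cA(2\W z_1)\ra&=b^2\|\G\|^2+2b\la\G,h\ra+b\la q,\cA\G\ra+\la m^\perp,\cA h\ra,\\
\la m^\perp,\cA h\ra&=2\kappa_1\mu+O(\cN^2).
\end{align*}
Hence
\begin{equation}\label{vir}
\beta^{-1}tH'-\mathcal V'=2\kappa_1\mu+b\la q,\cA\G\ra+O(\cN^2).
\end{equation}

\medskip\noindent\textbf{Step 3}: \emph{the scaling mode.} Let $\Xi=\nabla\Delta^{-1}\cA\G$. It is the rescaling of a fixed vector field of size $O(R^{-3}\log R)$, so $\|\Xi\|+\|t\Xi_t\|\lesssim\ell$. Also $|b'|\lesssim\ell^{-1}\|v\|+t^{-1}\|m\|\lesssim\ell^{-1}\cN$. By \eqref{vt}, the quantity $\mathcal I=b\la v,\Xi\ra$ satisfies
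\[
|\mathcal I|\lesssim t\cL\cN,\qquad\mathcal I'=-b\la q,\cA\G\ra+O(\cN^2).
\]
For a constant $K$ to be chosen, put $\mathcal H=H+\beta t^{-1}(\mathcal I-\mathcal V)+K\cL^2$. By \eqref{coerc}, \eqref{vir} and Lemma~\ref{lem:pert},
\begin{equation}\label{calH}
c\cN^2+(K-C)\cL^2\le\mathcal H+2\kappa_1\mu\le C_K\cN^2,\qquad|t\mathcal H'-2\beta\kappa_1\mu|\le C_K\cN^2,
\end{equation}
where $c$ and $C$ do not depend on $K$.

\medskip\noindent\textbf{Step 4}: \emph{the indefinite term.} Let $p=-\ell\la v,\nabla\W^2\ra=O(\cN)$. Then
\[
\ell\mu'=p-\beta\delta b\|G\|^2=p+O(\cL),
\]
which proves the bound for $\mu'$. By \eqref{vt},
\[
\ell p'=\ell^2\la q,\Delta\W^2\ra+O(\cN)=c_2\kappa_1+O(\cN),\qquad c_2=2\|\nabla W^2\|^2>0.
\]
Using the positive term $p^2$ to absorb $O(\cL|p|)$, we find
\begin{equation}\label{av1}
\ell(\mu p)'\ge c_2\kappa_1\mu-C\cL^2-C|\mu|\cN.
\end{equation}
Next let $\Theta=\ell^{-1}\la z_2,\chi(a)\W\ra$. By \eqref{basic}, $|\Theta|\lesssim t\log^2t\,\cN$. Since $\partial_tz_2=\Delta z_1+Vz_1+m\Re\phi$,
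\[
\ell\Theta'=\la z_1,(\tilde V-L)(\chi(a)\W)\ra+\la m\Re\phi,\chi(a)\W\ra+O(\ell\log^2t\,\cN).
\]
Here $L(\chi(a)\W)=O(\ell t^{-4})$ is supported in $t\le r\le2t$. In $r\le2t$ we have $|\tilde V|\lesssim t^{-2}$ and $|\tilde\phi|\lesssim\delta/t$. So \eqref{basic} gives $\ell\Theta'=\mu+O(\delta\log^2t\,\cN)$, and therefore
\begin{equation}\label{av2}
\ell(\mu\Theta)'=\mu^2+o(\cN^2).
\end{equation}
By \eqref{av1} and \eqref{av2}, for a large constant $K'$ and small $t$, the form $\mathcal J=c_2^{-1}\mu p+K'\mu\Theta$ satisfies
\begin{equation}\label{J}
|\mathcal J|\lesssim\cN^2,\qquad\ell\mathcal J'\ge\kappa_1\mu-\tfrac c8\cN^2-C\cL^2.
\end{equation}

\medskip\noindent\textbf{Step 5}: \emph{conclusion.} For $N\ge\beta$ we define
\[
\cF_N=\mathcal H-2(N+\beta)\delta\mathcal J.
\]
Fix $K=5C$, with $C$ the larger of the constants in \eqref{calH} and \eqref{J}. Then \eqref{F1} holds for small $t$. Moreover
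\begin{align*}
t\cF_N'-N\cF_N&\le2(N+\beta)(\kappa_1\mu-\ell\mathcal J')-N\big(c\cN^2+4C\cL^2\big)+\big(C_K+O_N(\delta)\big)\cN^2\\
&\le-\big(\tfrac c2N-C_K-O_N(\delta)\big)\cN^2,
\end{align*}
which is at most $-2\cN^2$ if $N$ is large and $t\le t_N$. Finally we restore the sources. Since $|\cF_N|\lesssim\delta^{-1}\cN^2$, they change $\cF_N'$ by $O(t^{N'})\cN$ for every $N'$. This gives \eqref{F2}, after decreasing $t_N$. \qed

\section{Construction of the solution}\label{sec:constr}

We now consider the nonlinear system \eqref{lin}, \eqref{mid}. Put
\[
\|w\|_{X^k}=\|z\|_{k+1}+\|u\|_k+\|m\|_k+\|v\|_k.
\]
The next lemma is proved in Section~\ref{sec:high}.

\begin{lem}\label{lem:high}
For Schwartz data at a time $T>0$ there is a unique local Schwartz solution. It depends continuously on the data and persists as long as $\|w\|_{X^{10}}$ is bounded. For $k\ge10$ there is $C_k$ such that, if $\|w\|_{X^{k-1}}\le M$ on $[T,t]$, then for all $N$
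\begin{equation}\label{high}
\|w(t)\|_{X^k}\lesssim_{k,M,N}T^{-C_k}\|w(T)\|_{X^k}+\sup_{T\le s\le t}s^{-C_k}\|z(s)\|+t^N.
\end{equation}
\end{lem}

By Proposition~\ref{prop:app}(b), Sobolev's inequality and the equation, there is $C_*>0$ with the following property. For small $t$, the pair \eqref{mid} is admissible with a fixed constant as long as
\begin{equation}\label{boot}
\|w(t)\|_{X^{10}}\le t^{C_*}.
\end{equation}
Under \eqref{boot} we may thus apply Proposition~\ref{prop:lin}.

Choose a vector field $u_0\in C_c^\infty$ with $\int W^2\nabla\cdot u_0=1$. At time $T$ let
\[
w_-=\big(\chi(a)\W,\ s_0\ell^{-1}u_0(x/\ell),\ 0\big).
\]
For this triple $\kappa=1+o(1)$, $\mu=s_0$ and $\cN\lesssim s_0+o(1)$. By \eqref{F1} we can fix a small $s_0>0$, independent of $N$, such that
\begin{equation}\label{neg}
\cF_N(w_-)\le-s_0
\end{equation}
for small $T$. Also $\|w_-\|_{X^k}\lesssim T^{-C_k}$, after enlarging $C_k$.

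\begin{lem}\label{lem:two}
Let $N\ge\max(N_0,2\beta)$. Let $w$ be a solution on $[T,T']\subset(0,t_N]$ which satisfies \eqref{boot}, $w(T)=\theta w_-$ and $\cF_N(T')\ge-M(T')^N$. Then
\[
|\theta|\lesssim_{M,N}T^{N/2},\qquad\|z(t)\|\lesssim_{M,N}t^{N/2-3\beta}\quad\text{on }[T,T'].
\]
\end{lem}

\begin{proof}
Integrating \eqref{F2} and using \eqref{neg}, we obtain
\[
\cF_N(t)\le t^N,\qquad s_0\theta^2T^{-N}+\int_T^{T'}t^{-N-1}\cN^2\,dt\le M+1.
\]
Since $|\mu'|\lesssim\ell^{-1}\cN$, Cauchy--Schwarz gives $|\mu(t)|\lesssim\delta^{-1}t^{N/2}$. By \eqref{F1} we have $\cN^2\lesssim t^N+\delta^{-1}\cN|\mu|$. Hence $\cN\lesssim\delta^{-2}t^{N/2}$ and $\|z\|\lesssim\delta^{-3}t^{N/2}$.
\end{proof}

\begin{prop}\label{prop:exist}
For some $t_0>0$, the system \eqref{lin}, \eqref{mid} has a negligible solution on $(0,t_0]$.
\end{prop}

\begin{proof}
Fix a large $N$, and then a small $t_0\le t_N$. For $0<T<t_0$ consider the solutions with data $w(T)=\theta w_-$. Let $I$ be the closure of the component of $0$ in $\{\theta:\cF_N(T)>-T^N\}$. By \eqref{neg}, $I\subset\{s_0\theta^2\le T^N\}$.

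Let $\theta\in I$. As long as \eqref{boot} and $\cF_N\ge-t^N$ hold, Lemmas~\ref{lem:two} and~\ref{lem:high} give $\|w\|_{X^{10}}\le C_Nt^{N/2-C}$, with $C$ independent of $N$. For $N$ large and $t_0$ small, this is a strict improvement of \eqref{boot}. So the solution exists and satisfies \eqref{boot} until either $t=t_0$ or $\cF_N=-t^N$.

Suppose that for every $\theta\in I$ the second event occurs, at a first time $t_\theta<t_0$. At that time $\mu\ne0$ and $\cN^2\gtrsim\delta t^N$, by \eqref{F1}. Thus \eqref{F2} gives $(t^{-N}\cF_N)'\le-c\delta/t+\ell<0$ there. It follows that $t_\theta$ and $\mu(t_\theta)$ are continuous on $I$. At the endpoints of $I$ we have $t_\theta=T$, and $\mu=s_0\theta$ has opposite signs. This is a contradiction. Hence for each $T$ there is $\theta_T$ such that the corresponding solution $w_T$ satisfies \eqref{boot} on $[T,t_0]$.

For any $N'>N$, apply Lemma~\ref{lem:two} to $\cF_{N'}$ with $T'=\min(t_{N'},t_0)$. By \eqref{boot}, the constant $M$ does not depend on $T$. We conclude that $\theta_T=O(T^{N'})$ and $\|z_T(t)\|=O(t^{N'})$ for every $N'$, uniformly in $T$. By \eqref{high} and induction on $k$, the same holds for $\|w_T(t)\|_{X^k}$ for all $k$. The equation bounds the time derivatives. Along a sequence $T\to0$, the Arzel\`a--Ascoli theorem yields the desired solution.
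\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:exist} there is a smooth solution $(\psi,n)$ which differs from $(\psi_*,n_*)$ by negligible functions. It therefore satisfies the bounds of Proposition~\ref{prop:app}. Part (d) gives (i), by dyadic decomposition in $r$ and the embedding $L^{4/3}\subset\dot H^{-1}$. The first claim of (ii) follows from (c) and \eqref{A1}.

By (c), $\|\psi\|+\|n\|\lesssim t^{-\epsilon}$. The equations then give $\|\psi_t\|_{H^{-3}}+\|n_{tt}\|_{H^{-5}}\lesssim t^{-\epsilon}$. Also $\|B\|+\|\W^2\|_{L^{4/3}}\lesssim t$. So on $[t/2,t]$ the functions $\psi-B$ and $\tilde n$ vary by $O(t^{1/2})$ in $H^{-5}$. We interpolate with (c) and sum over dyadic intervals. This shows that $\tilde n$ converges in $L^2$ and that $\psi-B$ converges in $H^s$ for $s<\min(\sigma,2)$. As $B\to0$ in $L^2$, (ii) follows.

If $\nu>1$, then $\sigma>1$ and we may take $s=1$. Since $\|\nabla(B-t^{i\alpha_0}\W)\|\lesssim\ell/\sqrt t$, we get $\tilde\psi\to\psi_0$ in $\dot H^1$. By (d), the energy flux through the sphere of radius $r$ is $O(r^{6-4\beta+\epsilon})+O(r^{-1})$, which tends to zero as $r\to\infty$. So $E$ is conserved, and this bounds $\|n_t\|_{\dot H^{-1}}$.
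\end{proof}

\section{Optimality of the range}\label{sec:opt}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Let $n_T(s,x)=T^{2\beta}n(Ts,T^\beta x)$, and define $h_T$ from $|\psi|^2$ in the same way. As $T\to0$, both converge in $L^2_{loc}$ to $h=s^{-2\beta}W^2(s^{-\beta}x)$. The wave equation becomes
\[
\partial_s^2n_T=T^{2-2\beta}\Delta(n_T-h_T).
\]
If $\beta\le1$, the right side tends to zero in distributions, so $\partial_s^2h=0$. This is false, since $h(s,0)=s^{-2\beta}$ and $\beta>0$.
\end{proof}

\begin{prop}\label{prop:energy}
Let $s>\nu-\frac12>0$. Let $\psi=\W+\tilde\psi$, $n=\W^2+\tilde n$ be a smooth radial solution of \eqref{Z} with
\begin{equation}\label{small}
\|\nabla\tilde\psi\|_{L^2(r\le2t)}\lesssim t^s,\qquad\|\tilde n\|_{L^2(r\le\rho)}\lesssim\rho^s\quad\text{for }t\le\rho\le2\sqrt t.
\end{equation}
If $\tilde\psi(t)$ converges in $\dot H^1$ as $t\to0$, then $\nu>1$.
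\end{prop}

For $\nu\le1$ and $\alpha_0=0$, the solutions of Theorem~\ref{thm:main} satisfy \eqref{small} for every $s<2\nu-1$. This can be read off from \eqref{final} below.

\begin{proof}
Suppose $\nu\le1$. We may assume $s<1$. Note that $t^s|\log t|^C=o(\delta)$ for every $C$. By the radial Sobolev inequality, $r|\tilde\psi|=o(1)$ in $r\le2\sqrt t$, and $|\tilde\psi|\lesssim t^{-1}+t^s/r$ in $r\le2t$. With $q=\tilde n-2\W\tilde\psi_1$, the equations give
\begin{equation}\label{two}
\partial_t^2\W^2+\tilde n_{tt}=\Delta(q-|\tilde\psi|^2),\qquad q\W=\partial_t\tilde\psi_2-(\Delta+3\W^2)\tilde\psi_1-\tilde n\tilde\psi_1.
\end{equation}
Let $\operatorname{Av}$ denote the average in $t$ against $T^{-1}\varphi(t/T)$, for a fixed bump function $\varphi\ge0$ supported in $(1,2)$. On the right sides below we identify $t$ with $T$.

We test the first equation with $\Gamma_1=\chi(a)\Gamma(R)$. By \eqref{Q}, $\la\partial_t^2\W^2,\Gamma_1\ra=(2c_1+o(1))\delta^2$. The other terms satisfy
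\begin{align*}
|\operatorname{Av}\la\tilde n_{tt},\Gamma_1\ra|&\lesssim t^s\delta^2\log^2t,\\
|\la\nabla|\tilde\psi|^2,\nabla\Gamma_1\ra|&\lesssim t^s(\delta+t^s),\\
|\la q,\Delta\Gamma_1-\chi(y)\G\ra|&\lesssim(t^{s/2}+\delta)\delta^2|\log t|.
\end{align*}
The last line uses that $\Delta\Gamma_1-\chi(y)\G=O(\ell^2r^{-4}|\log t|)$ is supported in $t\le r\le2\sqrt t$. Hence $\operatorname{Av}\la q,\chi(y)\G\ra\sim\delta^2$.

We test the second equation with $2\chi(y)\Y$. The left side gives $\la q,\chi(y)\G\ra$. The first two terms on the right contribute $o(\ell/\sqrt t)$ on average, because $r|\tilde\psi|=o(1)$ and $(\Delta+3\W^2)\Y=0$. The last term is bounded by
\[
t^s(\delta|\log t|+t^s)+\sum_{\rho\ge t\text{ dyadic}}\ell\rho^{s-1}=o(\delta^2).
\]
So $\delta^2=o(\ell/\sqrt t)$. This says that $t^{\nu-1}\to0$, a contradiction.
\end{proof}

\section{Technical details}\label{sec:tech}

Subsections \ref{sec:cl}--\ref{sec:done} prove Proposition~\ref{prop:app}. There $0<t\le\frac14$, and $(z,q)$ denote the corrections from which $(\psi_*,n_*)$ is built.

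\subsection{Symbol classes}\label{sec:cl}
Put $\rho_1=(r^2+\ell^2)^{1/2}$, $\rho_2=(r^2+t^2)^{1/2}$, $\rho_3=(r^2+t)^{1/2}$ and
\[
\varrho=\frac{\rho_2}{\la r\ra},\qquad\tau=\frac t{\rho_3^2},\qquad\varkappa=\tau\la r\ra,\qquad P=\frac{\rho_3^{\sigma-2}}{\la r\ra^{\sigma}},\qquad\vartheta=\frac{r^2}{4t}.
\]
The weights $\varrho,\tau,\varkappa$ are bounded. For $y\le2$ we have $\tau\sim\varkappa\sim1$ and $P\sim\delta/t$. For $y\ge1$ we have $P\sim r^{-2}\varrho^\sigma$ and $\varrho\varkappa\sim t/r$.

For a weight $\mathsf w$, let $S(\mathsf w)$ be the space of smooth functions with
\[
\rho_1^{|\alpha|}|(t\partial_t)^j\partial_x^\alpha h|\lesssim_{j,\alpha,\epsilon}\mathsf w\,(t/\la r\ra)^{-\epsilon}\qquad\text{for all }j,\alpha\text{ and }\epsilon>0.
\]
We consider sums $\sum_{k\in\mathbb Z}e^{ik\vartheta}h_k$, where the \emph{modes} $h_k$ with $k\neq0$ are supported in $y\ge1$ and the seminorms decay rapidly in $k$. A function belongs to $\cZ_{\gamma,j}$, $\cE_{\gamma,j}$, $\cM_{\gamma,j}$ or $\cD_{\gamma,j}$ if it has such a representation with $h_k\in S(\varrho^\gamma\varkappa^j\mathsf w)$, where $\mathsf w$ is given by the following table:
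\[
\begin{array}{c|ccc}
&k=0&k=1&k\ne0,1\\\hline
\cZ&P&P\varkappa^\sigma&\tau P\varkappa^\sigma\\
\cE&(\rho_1^{-2}+t^{-1})P&t^{-1}P\varkappa^\sigma&t^{-1}P\varkappa^\sigma\\
\cM&\rho_2^{-2}\la r\ra^{-2}&\tau^2\rho_2^{-2}\varkappa^\sigma&\tau^2\rho_2^{-2}\varkappa^\sigma\\
\cD&t^{-2}\rho_1^{-2}\la r\ra^{-2}&t^{-2}\rho_1^{-2}\varkappa^\sigma&t^{-2}\rho_1^{-2}\varkappa^\sigma
\end{array}
\]
The classes $\cZ,\cM$ will contain the corrections of $\psi,n$, and $\cE,\cD$ the errors $e_1,e_2$. An index $\infty$ denotes an intersection, and we omit the index $j=0$. Since $\varrho^2\varkappa\le t/\la r\ra$, elements of $\cE_{\infty,\infty}$ and $\cD_{\infty,\infty}$ are negligible. On the modes, the operators act by
\begin{equation}\label{modes}
\begin{aligned}
e^{-ik\vartheta}(i\partial_t+\Delta)e^{ik\vartheta}&=(k-k^2)\frac{r^2}{4t^2}+i\Big(\partial_t+\frac{kr}t\partial_r+\frac{2k}t\Big)+\Delta,\\
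e^{-ik\vartheta}\partial_t^2e^{ik\vartheta}&=\Big(\partial_t-\frac{ikr^2}{4t^2}\Big)^2.
\end{aligned}
\end{equation}

Let $q^{(1)}=\chi(y)t^{-2}Q(R)$. We use the ansatz
\[
\psi_*=B+z,\qquad n_*=|B|^2+2\Re(\bar Bz)+q^{(1)}+q.
\]
With $\cS z=(i\partial_t+\Delta)z+|B|^2z+2\Re(\bar Bz)B$, the errors are
\begin{align*}
e_1&=(i\partial_t+\Delta+|B|^2)B+\cS z+(q^{(1)}+q)(B+z)+2\Re(\bar Bz)z,\\
e_2&=\partial_t^2|B|^2-\Box(q^{(1)}+q)+2\partial_t^2\Re(\bar Bz)+\Delta|z|^2.
\end{align*}
The functions $B\in S(\ell\rho_1^{-2})$ and $q^{(1)}\in S(\delta^2\rho_1^{-2})$ are supported in $y\le2$, where $\ell P\sim\delta^2\lesssim\varrho^\sigma$. Moreover $tP=\tau(\rho_3/\la r\ra)^\sigma\lesssim\tau\varrho^{\sigma/2}$. Comparing weights, we obtain
\begin{equation}\label{map}
\begin{gathered}
\cS\cZ_{\gamma,j}\subset\cE_{\gamma,j},\qquad\partial_t^2\cM_{\gamma,j}\subset\cD_{\gamma,j},\qquad\Delta\cM_{\gamma,j}\subset\cD_{\gamma,j+1},\\
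\cM_{\gamma,j}\cZ_{\gamma',j'}\subset\cE_{\gamma+\gamma',j+j'+1},\qquad\Delta(\overline{\cZ_0}\,\cZ_{\gamma,j})\subset\cD_{\gamma+\sigma,j},\\
B\cM_\gamma\subset\cE_\gamma,\qquad B\cZ_0\cZ_\gamma+q^{(1)}\cZ_\gamma\subset\cE_{\gamma+\sigma},\qquad\partial_t^2(B\cZ_\gamma)\subset\cD_{\gamma+\sigma}.
\end{gathered}
\end{equation}
The last line also holds with any factor conjugated.

\subsection{Polyhomogeneous expansions}
In this subsection and the next we work on $r\le2$. A smooth function on $(0,\infty)$ is \emph{polyhomogeneous} if it has, at $0$ and at $\infty$, termwise differentiable asymptotic expansions in terms $s^\alpha\log^js$, $\alpha\in\mathbb C$, with finitely many terms up to any given order. Let $\cP$ consist of the finite sums of products
\[
e^{ik\vartheta}t^\alpha(\log t)^jF_1(R)F_2(a)F_3(y)
\]
with polyhomogeneous $F_i$. We require that one $F_i$ vanishes near $0$ or that all three are smooth on $\R^4$, and that $F_3$ is supported in $y\ge1$ if $k\ne0$. The class $\cP$ is closed under products, conjugation, $\partial_t$ and $\Delta$.

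Let $(\ell_1,\ell_2,\ell_3,\ell_4)=(\ell,t,\sqrt t,1)$. If we fix $r/\ell_i$ and let $t\to0$, each mode has an expansion in terms $t^\alpha(\log t)^jF(r/\ell_i)$. We call it the expansion at scale $i$. At scale $1$ the coefficients are smooth on $\R^4$. The weights that we use are comparable to a power of $t$ in the zone $r\le\ell_1$, and to a monomial in $t,r$ in each zone $\ell_i\le r\le\ell_{i+1}$.

\begin{lem}\label{lem:phg}
A mode of an element of $\cP$ lies in $S(\mathsf w)$ if and only if none of its four expansions contains a term which exceeds $\mathsf w$ by a power of $t$ at that scale. In this case each term of an expansion obeys the bounds of $S(\mathsf w)$ in the zones adjacent to its scale.
\end{lem}

\begin{proof}
Necessity is clear, and so is the claim in $r\le\ell_1$. In the zone $\ell_i\le r\le\ell_{i+1}$ put $s_1=\ell_i/r$ and $s_2=r/\ell_{i+1}$. Then $\mathsf w\sim s_1^{b_1}s_2^{b_2}$, and $t$ is a power of $s_1s_2$. The factors belonging to the other scales can be expanded with remainder $O(t^N)$. Up to such remainders the mode therefore lies in $\mathcal U_1\otimes\mathcal U_2$, where $\mathcal U_h$ is a finite dimensional space of functions of $s_h\in(0,1]$, polyhomogeneous at $0$. Let $\mathcal U_h'$ be the subspace of functions with no exponent of real part below $b_h$. The conditions at scales $i$ and $i+1$ say that the mode lies in $\mathcal U_1\otimes\mathcal U_2'$ and in $\mathcal U_1'\otimes\mathcal U_2$. It then lies in $\mathcal U_1'\otimes\mathcal U_2'$, which gives both claims.
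\end{proof}

We shall use the following classical fact about Kummer's equation. The function $t^{d/2}F(y)$ solves the free Schr\"odinger equation if and only if
\[
F''+\tfrac3yF'+\tfrac i2(dF-yF')=0.
\]
This equation has an even entire solution with $F(0)=1$. At infinity it has a basis of solutions with differentiable asymptotic series whose leading terms are
\begin{equation}\label{kummer}
y^d\qquad\text{and}\qquad e^{iy^2/4}y^{-d-4}.
\end{equation}

\subsection{The iteration near the origin}
\begin{lem}\label{lem:step}
Let $\gamma\ge\eta$.
\begin{enumerate}
\item[(a)] For $h\in\cE_\gamma\cap\cP$ there is $z\in\cZ_\gamma\cap\cP$ with $h+\cS z\in\cE_{\gamma+\eta}$.
\item[(b)] For real $h\in\cD_\gamma\cap\cP$ there is a real $q\in\cM_\gamma\cap\cP$ with $h-\Box q\in\cD_{\gamma+\eta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathsf w_0=1$, $\mathsf w_1=(\rho_1/\rho_2)^{\eta/(\beta-1)}$, $\mathsf w_2=(\rho_2/\rho_3)^{2\eta}$ and $\mathsf w_3=\rho_2^\eta$. The weight $\mathsf w_i$ is comparable to $\varrho^\eta$ at the first $i$ scales and to $1$ at the others. For $i=1,2,3$ in turn, we improve the error from $\mathsf w_{i-1}\cE_\gamma$ to $\mathsf w_i\cE_\gamma$, and likewise for $\cD_\gamma$. By Lemma~\ref{lem:phg} it suffices to cancel a finite part $h_i$ of the expansion at scale $i$, without worsening the bounds at the other scales. We solve the following model equations exactly and multiply the solutions by the indicated cutoffs:
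\[
\begin{array}{c|c|c|c}
i&\text{(a)}&\text{(b)}&\text{cutoff}\\\hline
1&(\Delta+\W^2)\hat z+2\W^2\Re\hat z=-t^{-i\alpha_0}h_1&\Delta q=h_1&\chi(a)\\
2&\Delta z=-h_2&\Box q=h_2&(1-\chi(R))\chi(y)\\
3&(i\partial_t+\Delta)z=-h_3&-q_{tt}=h_3&1-\chi(a)
\end{array}
\]
Here $\hat z=t^{-i\alpha_0}z$. At scale $i$, the omitted parts of $\cS$ and $\Box$ are smaller by a factor $t$ or $\delta^2$. This gain suffices because $\eta\le\min(1,\sigma)$. By \eqref{map}, it remains to find model solutions which obey the bounds of $\mathsf w_{i-1}\cZ_\gamma$ or $\mathsf w_{i-1}\cM_\gamma$ in the two zones adjacent to scale $i$. The wave equation at scale $2$ will need a modification. In (b) we take real parts at the end.

\medskip\noindent\emph{Particular solutions near the endpoints.} We look for finite sums of terms $t^\alpha(\log t)^jF(r/\ell_i)$. By descending induction on $j$, each model equation reduces to ordinary differential equations. At scale $1$ we treat the real and imaginary parts separately. All endpoints except $y=\infty$ are regular singular points. There, variation of constants with termwise primitives gives a polyhomogeneous solution. Up to logarithms, its size is that of the source times $r^2$, or times $t^2$ for the wave equation at $a=\infty$ and $y=0$. In view of Lemma~\ref{lem:phg} and the table of weights, this is the required bound.

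At $y=\infty$ we construct a formal series for each mode, inverting at each order the leading part of \eqref{modes}. For the Schr\"odinger equation this is $i\partial_t$ if $k=0$, the transport operator if $k=1$, and multiplication by $(k-k^2)r^2/4t^2$ otherwise. The first two are inverted on monomials, with an additional logarithm in resonant cases. The solution has the size of the source times $t$, $t$ and $t\tau$, respectively. For $\partial_t^2$ the factors are $t^2$ if $k=0$ and $t^2\tau^2$ otherwise. These are again the ratios in the table of weights. Borel's lemma turns the series into a function which solves the equation up to a rapidly decreasing remainder. We remove this remainder by variation of constants from $y=\infty$.

\medskip\noindent\emph{Passing from the inner to the outer endpoint.} At scale $1$ we take the solution which is smooth and vanishes at $R=0$. At scales $2$ and $3$ we take the particular solution at the inner endpoint. Apart from the wave equation at scale $2$, the equations have no interior singular point, so these solutions extend to $(0,\infty)$. At the outer endpoint they differ from the particular solution there by homogeneous solutions. Up to logarithms, the latter behave as follows.
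\begin{itemize}
\item For the elliptic equations they are bounded at infinity. This suffices, since the weight is non-decreasing in $r$ in the outer zone.
\item For $\Box$ and $\partial_t^2$ they are $O(|r^d|)$ in the outer zone, with $\Re d\ge\gamma-2$.
\item For $i\partial_t+\Delta$ they behave like $r^d$ and $e^{i\vartheta}r^d\tau^{d+2}$, by \eqref{kummer}. Here $\Re d\ge\sigma-2+\gamma$, so that $\Re d+2\ge\sigma$.
\end{itemize}
In all cases the required bounds hold.

\medskip\noindent\emph{The light cone.} For $\Box q=h_2$, we cut off the particular solutions at the two endpoints to $a<\frac12$ and $a>2$. We are left with sources $t^{\alpha-2}(\log t)^jJ(a)$, where $J\in C_c^\infty(0,\infty)$. We have $-\Box(t^\zeta F(a))=t^{\zeta-2}D_\zeta F$ with
\[
D_\zeta=(a^2-1)\partial_a^2+\big(2(1-\zeta)a-\tfrac3a\big)\partial_a+\zeta(\zeta-1).
\]
The exponents at $a=1$ are $0$ and $\zeta+\frac32$. For $\zeta+\frac32\notin\mathbb Z$, the equation $D_\zeta F=J$ has a smooth solution on $(0,\infty)$ with $F(1)=0$, and $D_\zeta F=0$ has one with $F(1)=1$. Both are meromorphic in $\zeta\in\mathbb C$. Indeed, the Taylor coefficients at $a=1$ are rational in $\zeta$, and for $\zeta$ in a bounded set the remainder after sufficiently many terms is given by a convergent Volterra iteration.

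Near $a=0$ both solutions are combinations of the regular solution and one which behaves like $a^{-2}$. For the homogeneous solution, the coefficient of the latter is not identically zero in $\zeta$. To see this, note that for $\zeta=-3$ the regular solution $(1-a^2)^{-3/2}$ is singular at $a=1$. Subtracting a multiple of the homogeneous solution, we thus find a meromorphic family $F_\zeta$, smooth on $\R^4$, with $D_\zeta F_\zeta=J$. Integrating over a small circle around $\alpha$, we set
\[
q_0=\frac{j!}{2\pi i}\oint\frac{t^\zeta F_\zeta(a)}{(\zeta-\alpha)^{j+1}}\,d\zeta.
\]
This is a finite sum of terms $t^\alpha(\log t)^{j'}F(a)$ with $F$ smooth on $\R^4$, and $-\Box q_0=t^{\alpha-2}(\log t)^jJ(a)$. For large $a$ it is a homogeneous solution, as considered above. We multiply $q_0$ by $\chi(y)$ only, without a cutoff at $R\sim1$. Then $\chi(y)q_0\in\cM_\gamma$, and $\Box(\chi(y)q_0)$ vanishes for small $a$. So the improvement at scale $1$ is preserved.
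\end{proof}

Let $F$ be the entire solution of Kummer's equation with $d=\sigma-2+2i\alpha_0$ and $F(0)=1$. We start the iteration with $q=0$ and
\[
z=z^{(1)}=t^{i\alpha_0}\frac\delta t\Big[\chi(y)\big(U(R)-c_0\big)+c_0F(y)\Big].
\]
By \eqref{kummer}, $z^{(1)}\in\cZ_0\cap\cP$. The equations for $Q$, $U$ and $F$ show that
\[
(i\partial_t+\Delta+|B|^2)B,\ \ \cS z^{(1)}+q^{(1)}B\in S(tP\rho_1^{-2}),\qquad\partial_t^2|B|^2-\Box q^{(1)}\in S(\delta^2t^{-2}\rho_1^{-2}),
\]
and these three functions are supported in $y\le2$. By \eqref{map}, the errors therefore lie in $\cE_\eta\times\cD_\eta$.

Suppose that the errors lie in $(\cE_\gamma\times\cD_\gamma)\cap\cP^2$, with $\gamma\ge\eta$. We first correct $q$ by Lemma~\ref{lem:step}(b), which keeps $e_1$ in $\cE_\gamma$. Then we correct $z$ by Lemma~\ref{lem:step}(a). By \eqref{map}, the new errors lie in $\cE_{\gamma+\eta}\times\cD_{\gamma+\eta}$.

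We sum the corrections asymptotically in the usual way: the $k$-th one is multiplied by $\chi(\varrho/\epsilon_k)$, with $\epsilon_k\to0$ sufficiently fast. By \eqref{map}, the errors of the sum lie in $\cE_\infty\times\cD_\infty$. Finally we multiply $z$ and $q$ by $\chi(r)$. Since $\varrho\sim1$ for $r\ge1$, we obtain functions on all of $\R^4$ with errors in $\cE_{\infty,0}\times\cD_{\infty,0}$.

\subsection{The remote region}
Suppose that $(e_1,e_2)\in\cE_{\infty,j}\times\cD_{\infty,j}$. Terms supported in $y\le2$ already lie in the classes with $j=\infty$. So we may assume that the errors are supported in $y\ge1$, and we may multiply the corrections by $1-\chi(y)$. If $h_k$ are the modes of $e_1$, we add to $z$ the function with modes
\[
z_0=i\int^th_0(s,r)\,ds,\qquad z_1=it\int_0^1s^2h_1(st,sr)\,ds,\qquad z_k=-\frac{4t^2h_k}{(k-k^2)r^2}\quad(k\ne0,1).
\]
The first integral starts at $0$ if $j\ge1$, and at $\frac14$ if $j=0$. For the second, note that the weight of $h_1$ is $t^{-1}r^{-2}\varrho^{\gamma-j}(t/r)^{j+\sigma}$ and that
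\[
\int_0^1\Big(\frac{sr}{\la sr\ra}\Big)^{\gamma-j}\frac{ds}s\lesssim\varrho^{\gamma-j}\log(2+r)\qquad\text{for }\gamma>j+1.
\]
The correction thus lies in $\cZ_{\infty,j}$. By \eqref{modes} and \eqref{map}, the new errors lie in $\cE_{\infty,j+1}\times\cD_{\infty,j}$.

Now let $h_k$ be the modes of the new $e_2$. We add to $q$ the function with modes $16t^4k^{-2}r^{-4}h_k$ for $k\ne0$, whose mode $0$ is a second primitive of $-h_0$ in $t$. Each integration starts at $0$ if the weight is integrable there, and at $\frac14$ otherwise. This correction lies in $\cM_{\infty,j}$ and can be taken real. The new errors lie in $\cE_{\infty,j+1}\times\cD_{\infty,j+1}$.

We sum asymptotically over $j$, with cutoffs $\chi(\varkappa/\epsilon_j)$. The resulting errors are negligible. Only the formula for $z_1$ is non-local in $r$. By induction, in the region $r\ge2$ the functions $z,e_1$ therefore consist of the mode $1$ alone, and $q,e_2$ of the mode $0$ alone. Finally we add a negligible function $c(t)\chi(r)$ to $q$ so that $\int e_2\,dx=0$.

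\subsection{Completion of the proof of Proposition~\ref{prop:app}}\label{sec:done}
We have proved (a), and we have
\begin{equation}\label{final}
\begin{gathered}
\psi_*=B+z,\qquad n_*=|B|^2+2\Re(\bar Bz)+q^{(1)}+q,\\
z\in\chi(r)z^{(1)}+\cZ_\eta,\qquad q\in\cM_\eta.
\end{gathered}
\end{equation}
The description of the modes in $r\ge2$ gives (d) and the derivative bounds in (b).

In $r\le2t$, \eqref{final} shows that $\phi_*-\W-\frac\delta tU(R)\in S(t^\eta\delta/t)$ and $V_*-\W^2-t^{-2}V_0(R)\in S(t^{\eta-2})$. This gives \eqref{A1}.

In $r\ge t$ we have $n_*-\W^2-q\in S(\delta^2r^{-2})$. On the modes $k\ne0$, the operator $t\partial_t$ costs a factor $\tau^{-1}$, and $\partial_r$ costs $y/\sqrt t$. The last bound in \eqref{A2} now follows from the table. The first two are clear for $B$. For $z\in\cZ_0$ they follow from $1+\omega^2\lesssim\tau^{\epsilon_0-1}$ and
\[
\tau^{\epsilon_0-1}tP\lesssim\big(t/\la r\ra^2\big)^{\epsilon_0},\qquad\tau^{-1}tP\varkappa^\sigma y^{\epsilon_0}\lesssim(t/r)^{\sigma-\epsilon_0}\quad(y\ge1),
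\]
where the right sides absorb the loss $(t/\la r\ra)^{-\epsilon}$.

For (c), we decompose into dyadic pieces $\rho_1\sim\rho\gtrsim\ell$ and ignore the same loss. For $s\le\min(\sigma,2)$, a piece of the mode $0$ of $z$ has $H^s$ norm $\lesssim\rho^{2-s}P\lesssim1$, and only $\rho\lesssim1$ occurs. A piece of a mode $k\ne0$ has $L^2$ norm $\lesssim(t/\rho)^\sigma$ and frequency $\sim|k|\rho/t$. These pieces are summable in $H^s$ for $s<\sigma$. In the same way $q$ is controlled in $H^{s'}$ for $s'<\eta$. The remaining part of $n_*-\W^2$ has $H^{s'}$ norm $\lesssim\delta^2\ell^{-s'}$, which is bounded for small $s'$. The $L^\infty$ bounds follow from $\ell P\lesssim\ell+\delta^2$ and $\ell^2\rho_2^{-2}\le\delta^2$. \qed

\subsection{Proof of Lemma~\ref{lem:high}}\label{sec:high}
We return to the notation of Section~\ref{sec:constr}. Put $\Phi=\phi_*+z$ and $F=V_*z+m\Phi-f$. The system reads
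\[
z_t=i(\Delta z+F),\qquad m_t=\nabla\cdot v,\qquad v_t=\nabla\big(m-|\Phi|^2+|\phi_*|^2\big)+g.
\]
We omit the negligible contributions of $f$ and $g$, and write $\mathcal X=\|w\|_{X^k}$. Let $D=x^\alpha\partial^{\alpha'}$ with $|\alpha|+|\alpha'|\le k$. The commutators $[D,\Delta]$ and $[D,\nabla]$ are combinations of such operators. By Proposition~\ref{prop:app}(b), the commutators $[D,\phi_*]$ and $[D,V_*]$ lower the order by one, at the cost of a factor $t^{-C}$. In each nonlinear term we put the factor with fewer derivatives in $L^\infty$. As $k\ge10$, it is controlled by $M$, up to a factor $t^{-C}$. In this way we get $\|F\|_k+\|z_t\|_{k-1}\lesssim t^{-C}\mathcal X$ and
\begin{align*}
DF_t&=i(V_*+m)\Delta Dz+\Phi\,\nabla\cdot Dv+O_{L^2}(t^{-C}\mathcal X),\\
D\nabla\big(|\Phi|^2-|\phi_*|^2\big)&=2\Re(\bar\Phi\nabla Dz)+O_{L^2}(t^{-C}\|z\|_k).
\end{align*}
Since $Dz_t=i(\Delta Dz+DF+[D,\Delta]z)$, we have
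\[
\frac d{dt}\big(\|\nabla Dz\|^2-2\la DF,Dz\ra\big)=-2\la\Delta Dz+DF,i[D,\Delta]z\ra-2\la DF_t,Dz\ra.
\]
We integrate by parts once in the terms containing $\Delta Dz$ and $\nabla\cdot Dv$, and use that $V_*+m$ is real. Modulo $O(\mathcal X^2+t^{-C}\mathcal X\|z\|_k)$, this gives
\begin{align*}
\frac d{dt}\big(\|\nabla Dz\|^2-2\la DF,Dz\ra\big)&\equiv2\la Dv,\Re(\bar\Phi\nabla Dz)\ra,\\
\frac12\frac d{dt}\big(\|Dm\|^2+\|Dv\|^2+\|Du\|^2\big)&\equiv-2\la Dv,\Re(\bar\Phi\nabla Dz)\ra,\\
\frac d{dt}\|\la r\ra^{k+1}z\|^2&\equiv0.
\end{align*}
The last line uses $|\phi_*|\lesssim t^{-C}\la r\ra^{-2}$. Let $E_k$ be the sum of the differentiated quantities over all $D$. The top order terms cancel. By interpolation, $t^{-C}\mathcal X\|z\|_k\le\epsilon\mathcal X^2+C_\epsilon t^{-C'}\|z\|^2$. Therefore
\[
\mathcal X^2\lesssim E_k+Ct^{-C'}\|z\|^2,\qquad E_k'\lesssim\mathcal X^2+t^{-C'}\|z\|^2,
\]
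and Gronwall's inequality gives \eqref{high}.

For local existence, place a radial Friedrichs mollifier in front of $m$ in the definition of $F$, and in front of $|\Phi|^2-|\phi_*|^2$. The regularized system is semilinear in $X^k$. It has the same cancellation, so the above estimates hold uniformly in the mollifier and we may pass to the limit. The same computation with $D=1$, applied to the difference of two solutions, gives uniqueness and continuous dependence in $X^0$, and interpolation gives the latter in every $X^k$. The continuation criterion follows from \eqref{high} by induction on $k$. \qed

\end{document}
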